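\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\cA}{{\cal A}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cX}{{\cal X}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\MM}{{\mathbb M}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\gG}{\mathfrak{G}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\cg}{\check{\mathfrak{g}}}
\newcommand{\cG}{\check{G}}
\newcommand{\D}{\on{D}}
\renewcommand{\H}{\on{H}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Bunt}{\on{\widetilde{Bun}}}
\newcommand{\Sp}{\on{Sp}}
\newcommand{\SO}{\on{SO}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\Sph}{\on{Sph}}
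\newcommand{\Rep}{\on{Rep}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Ker}{\on{Ker}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\RG}{\on{R\Gamma}}
\newcommand{\LS}{\on{LS}}
\newcommand{\KL}{\on{KL}}
\newcommand{\Loc}{\on{Loc}}
\newcommand{\QCoh}{\on{QCoh}}
\newcommand{\ICN}{\on{IndCoh}_{\on{Nilp}}}
\newcommand{\Poinc}{\on{Poinc}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\iso}{\,\widetilde\to\,}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newtheorem{Lm}{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{Pp}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newenvironment{Prf}{\par\noindent{\it Proof }}{\hfill$\square$\medskip}
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1.}}
\newcommand{\Sect}[1]{\par\bigskip\medskip\centerline{\scshape #1}\par\nopagebreak\smallskip}
\newcommand{\No}[1]{\par\medskip\noindent #1\ }

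\begin{document}
\title{Theta-sheaves and the geometric Langlands equivalence for the metaplectic group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove the de Rham geometric Langlands conjecture for the metaplectic double cover of $\Sp_{2n}$, for every $n$ and every smooth projective complex curve. The category of genuine D-modules on Lysenko's stack of metaplectic bundles is shown to be equivalent, compatibly with Hecke functors, to the category of D-modules on $\Bun_{\SO_{2n+1}}$. It is therefore equivalent to the category of ind-coherent sheaves with nilpotent singular support on the stack of $\Sp_{2n}$-local systems.

The proof rests on two properties of the theta-sheaf. Theta-lifting in equal rank kills no nonzero D-module that is a direct image from a quasi-compact open substack. Besides, the theta-kernel has a modification at one point of the curve whose support is quasi-compact over both factors.
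\end{abstract}

\Sect{1. Introduction}

\No{1.1} The work of Shimura and Waldspurger on modular forms of half-integral weight led to the principle that genuine automorphic forms on the double cover of $\Sp_{2n}$ have the same parameters as automorphic forms on $\SO_{2n+1}$. A geometric setting for this principle is due to Lysenko \cite{L1}. For a curve $X$ and $G=\Sp_{2n}$ he introduced the $\mu_2$-gerbe $\Bunt_G\to\Bun_G$ of metaplectic bundles. He proved that genuine Hecke functors are indexed by representations of $\cG=\Sp_{2n}$, and he constructed an eigensheaf, the theta-sheaf. The problem he posed (\cite{L1}, 9.1) is to find the spectral decomposition of all genuine sheaves on $\Bunt_G$.

We solve this problem for D-modules over $\CC$. Let $\LS$ be the derived stack of de Rham $\cG$-local systems on $X$. We establish Hecke-equivariant equivalences
$$
\D_-(\Bunt_{\Sp_{2n}})\;\iso\;\D(\Bun_{\SO_{2n+1}})\;\iso\;\ICN(\LS),
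$$
where $\D_-$ stands for genuine D-modules. The second equivalence is the geometric Langlands theorem \cite{GLC1,GLC2,GLC5}. The first, a geometric Shimura correspondence, is our main result. It holds for the whole categories, including reducible parameters and non-tempered objects.

\No{1.2} The twisted Satake equivalence was extended to all covers by Finkelberg--Lysenko and Reich \cite{FL,Re}. Gaitsgory and Lysenko \cite{GL} set up the global theory and conjectured that the Hecke action factors through quasi-coherent sheaves on local systems. In the Betti setting Park \cite{Pa} constructs such an action, and Bogdanova \cite{Bo} constructs a quantum Langlands functor. The twisted global equivalence is recorded as open by Braverman, Finkelberg, Kazhdan and Travkin (\cite{BFKT}, 1.5), whose description of the local Weil category is one of our main tools.

Our equivalence is also a case of the quantum Langlands conjecture (cf. \cite{Ga}), namely that of $\Sp_{2n}$ at shifted level $-\frac12$, where the dual level is integral. The preprint \cite{OA} treats irrational levels. We know of no earlier proof of the full equivalence for a nontrivial cover of a semisimple group on curves of arbitrary genus.

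Our method uses non-holonomic D-modules, so it does not cover $\ell$-adic sheaves in positive characteristic.

\Sect{2. Theta-lifting and motivations}

\No{2.1} This section is not used in the proofs. Classically, the norm of a theta-lift from $\SO_{2n+1}$ to the metaplectic group of the same rank is governed by the central value $L(\frac12,\sigma)$ of the parameter $\sigma$. Geometrically this number should become the Clifford algebra of $\H^1(X,\sigma)$, and theta-lifting should be the desired equivalence tensored with a spinor module (\cite{L2} for $n=1$, and \cite{BFKT}, 1.5). So theta-lifting is not itself an equivalence.

We do not try to divide by the spinor module. Let $R$ be the monoidal category of all Hecke functors. On each side we choose one object whose Hecke translates present the D-modules on every quasi-compact open substack as a quotient of $R$. For $\SO_{2n+1}$ this is a Poincar\'e sheaf. For the metaplectic group it is a sheaf of twisted differential operators, as suggested by the exchange of Whittaker sheaves and Kac--Moody localization in \cite{Ga}. Both automorphic categories are then inverse limits of quotients of $R$. It remains to show that the two inverse systems are cofinal. This is a property of the two systems, and it can be checked using theta-lifting in spite of the extra tensor factor.

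\No{2.2} Two facts are needed for this check. The first is that theta-lifts do not vanish. By Rallis' tower principle \cite{Ral}, the first nonzero lift of a cusp form is cuspidal. A lift to a group of larger rank is non-tempered. Unlike cusp forms, cuspidal D-modules are always tempered \cite{Be}, so the first occurrence cannot come after equal rank.

The second is that lifting should change the degree of instability of bundles by a bounded amount. This fails for the standard theta-kernel. For functions one repairs it by applying the Hecke operator at a point $x$ whose eigenvalue is $L_x(\frac12,\sigma)^{-1}$. For sheaves this operator becomes a Koszul complex.

\Sect{3. Main results}

\No{3.1 {\scshape Notation}} Let $X$ be a smooth projective connected curve of genus $g$ over $\CC$. Fix a square root $\Omega^{1/2}$ of its canonical bundle. Categories are DG categories, and $\Hom$ denotes the complex of morphisms. A subcategory is {\it thick} if it is closed under shifts, cones and retracts.

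Points of a stack take values in arbitrary algebraically closed extensions of $\CC$. Fibres, inverse images and tensor products of D-modules are taken in the $!$-sense. A D-module all of whose fibres vanish is zero. Direct images and de Rham cohomology of stacks are the renormalized ones of \cite{DG1}, so they are continuous and satisfy base change.

\No{3.1.1} Set $G_n=\Sp(M_0)$ and $H_m=\SO(W_0)$, where $\dim M_0=2n$ and $\dim W_0=2m+1$. The letter $J$ stands for any of these groups, and we view $J$-bundles as vector bundles with an $\cO$-valued form. Let $\cA$ be the line bundle on $\Bun_{G_n}$ with fibre $\det\RG(X,M\otimes\Omega^{1/2})$, and let $\Bunt_{G_n}$ be the gerbe of its square roots. Write $\D_{G_n}$ for the category of D-modules on $\Bunt_{G_n}$ on which $-1\in\mu_2$ acts as $-1$. It identifies with the category of $\cA^s$-twisted D-modules on $\Bun_{G_n}$ for any $s\in\frac12+\ZZ$. Set $\D_{H_m}=\D(\Bun_{H_m})$. Using $\Omega^{1/2}$, we identify it with the half-twisted category of \cite{GLC1}.

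For $x\in X$ let $\Sph_J$ be the bounded equivariant derived category of holonomic D-modules on the affine Grassmannian at $x$, genuine ones if $J=G_n$. We denote its actions by $*$. For $J=G_n$ and for $J=H_n$ its heart is $\Rep(\cG)$, where $\cG=\Sp(V)$ and $\dim V=2n$ \cite{L1,FL,Re}. In both cases $V$ is declared odd and the commutativity constraint is corrected by the usual sign (\cite{L1}, 8.7; \cite{BD}, 5.3.21).

The object $V\in\Sph_J$ is the direct image of a rank one local system on an orbit $\Gr^\alpha_J$. For $H_n$ this orbit is the quadric of isotropic lines in $W_0$. For $G_n$ it is a line bundle over $\PP(M_0)$ (\cite{L1}, 8.5). If a modification $\cE_1$ of a $J$-bundle $\cE$ is given by a point of $\Gr^\alpha_J$ over a line $\lambda\subset\cE_x$, then
\begin{equation}\label{modif}
\cE/(\cE\cap\cE_1)=\cE_x/\lambda^{\perp}.
\end{equation}

By \cite{BF,DLYZ}, $\Sph_J$ is the category of perfect $\cG$-equivariant $\Sym(\cg[-2])$-modules. Let $\tau=\tau_J$ correspond to the augmentation module $\CC$. Then $\Ext^{>0}(\tau,\tau)=0$. Up to a shift, $\tau$ is the only module with one-dimensional cohomology. So it is preserved by the inversion of the loop group, and by Verdier duality $\DD$ up to a shift.

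\No{3.1.2} Let $R=\Rep(\cG)_{\on{Ran}}$ be the rigid symmetric monoidal category of (\cite{AGKRRV}, Sect.~11), and let $R^c$ be its subcategory of compact objects. It is generated by the objects $E\otimes\cF$ with $E\in\Rep(\cG^I)$ and $\cF\in\D(X^I)$. A continuous functor $R\to\cC$ amounts to a system of functors $\Rep(\cG^I)\to\cC\otimes\D(X^I)$ natural in the finite set $I$. Hecke functors define an action $\star$ of $R$ on $\D_J$.

The letter $U$ always denotes a quasi-compact open substack of some $\Bun_J$. We embed the corresponding category $\D(U)$ of (genuine) D-modules in $\D_J$ by the direct image. It then consists of the objects whose fibres vanish outside $U$. Set
$$
\D^*_J=\bigcup_U\D(U)\subset\D_J .
$$
Any $N\in R^c$ has {\it finite radius}: for each $U$ there is $U'$ such that $N\star\D(U)\subset\D(U')$ and $(N\star K)|_U$ depends only on $K|_{U'}$.

For $K\in\D(U)$ and $Y\in\D_J$ set $\<K,Y\>=\RG_{dR}(U,K\otimes Y)$. This does not depend on $U$. The inversion of the Hecke stack induces a tensor autoequivalence of $\Rep(\cG)$, and every such autoequivalence is isomorphic to the identity. So for $N\in R^c$ we have
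\begin{equation}\label{transp}
\<N\star K,Y\>\iso\<K,N\star Y\>,\qquad \<\tau*K,Y\>\iso\<K,\tau*Y\>.
\end{equation}

\No{3.2} Fix $n\ge1$ and write $G=G_n$, $H=H_n$. Let $P_G\in\D_G$ be the sheaf of differential operators on $\cA^{n+3/2}$, that is, the twisted D-module induced from $\cO$. Let $\Poinc\in\D_H$ be the vacuum Poincar\'e sheaf of \cite{GLC1}, which is compact and holonomic. Set $P_H=\DD\Poinc$.

\begin{Th}\label{main}
There is an equivalence of $R$-module categories $\Phi:\D_G\iso\D_H$ that identifies $\D^*_G$ with $\D^*_H$ and sends $P_G$ to $P_H$. Consequently, there is an equivalence of $R$-module categories
$$
\D_G\iso\ICN(\LS).
$$
\end{Th}

On the irreducible locus of $\LS$ one has $\ICN=\QCoh$ \cite{AG}. So we get the following.

\begin{Cor}
The Hecke action on $\D_G$ factors through $\QCoh(\LS)$. Every $\sigma\in\LS(\CC)$ is the eigenvalue of a nonzero genuine Hecke eigensheaf. For $\sigma$ irreducible, the category of such eigensheaves is equivalent to that of complexes of vector spaces.
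\end{Cor}

\No{3.3} In Sect.~5 we recall the theta-kernel $\theta_{n,m}$ on $\Bunt_{G_n}\times\Bun_{H_m}$. Pairing with it gives the theta-lifting functors $\D^*_{G_n}\to\D_{H_m}$ and $\D^*_{H_m}\to\D_{G_n}$.

\begin{Th}\label{nonvan}
For $m=n$ both theta-lifting functors are conservative.
\end{Th}

Say that a kernel $\cK$ on $\Bunt_G\times\Bun_H$ has {\it bounded support} if, for each $U$ in either factor, there is $U'$ in the other factor such that the fibres of $\cK$ over $U$ vanish outside $U\times U'$. Such a kernel defines continuous functors $F:\D_G\to\D_H$ and $F':\D_H\to\D_G$ on the whole categories. They have finite radius in the sense of 3.1.2, and $\<FK,K'\>\iso\<K,F'K'\>$ for $K\in\D^*_G$.

\begin{Th}\label{kernel}
There is a kernel $\cK$ of bounded support, bounded and holonomic over each quasi-compact open substack, with the following properties. The same properties hold for $F'$.

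\smallskip\noindent
1) $F(N\star K)\iso N\star F(K)$ for all $N\in R$ and $K\in\D_G$.\\
2) $F(\tau_G*K)\iso\tau_H*F(K)$ for all $K\in\D_G$.\\
3) $F$ is conservative on $\D^*_G$.
\end{Th}

\No{3.4} We use the following global results.

\smallskip\noindent
(A) (\cite{GLC1}, Sect.~1 and 5; \cite{GLC5}). The action of $R$ on $\D_H$ factors through its localization $\QCoh(\LS)$. There is an $R$-linear equivalence $\D_H\iso\ICN(\LS)$ that sends $\Poinc$ to $\cO$ and identifies the tempered subcategory with $\QCoh(\LS)$. By the definition of temperedness (\cite{AG}, Sect.~12), every object $\tau*Y$ is tempered.

\smallskip\noindent
(B) (\cite{Be}, 1.3). Every object of $\D^*_H$ is tempered.

\smallskip\noindent
(C) (\cite{GLC2}, Part II, in particular Theorem~13.4.2). Let $\KL$ be the category of $G(\cO)$-equivariant Kac--Moody modules of a given level. The localization functor $\Loc$ from $\KL_{\on{Ran}}$ to twisted D-modules on $\Bun_G$ commutes with Hecke functors and sends the vacuum module to the sheaf of differential operators. For each $U$ the functor $\KL_{\on{Ran}}\to\D(U)$ has a fully faithful right adjoint.

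\smallskip
The local result we take from \cite{BFKT} is stated in 7.1.

\Sect{4. Cyclic objects}

\No{4.1} By \cite{DG1}, each $\D(U)$ is compactly generated, $\DD$ is an anti-involution of its compact objects, and $\Hom(\DD K,Y)=\<K,Y\>$ in $\D(U)$ for $K$ compact. Call $K\in\D^*_J$ {\it small} if $K|_U$ is compact for every $U$. The objects of $R^c$ are dualizable and of finite radius, so they preserve small objects. Verdier duality exchanges the small and the compact objects of $\D_H$ \cite{DG2}, and $\DD(N\star K)\iso N^\vee\star\DD K$ by (\ref{transp}).

\begin{Def}
A small object $P\in\D_J$ is {\it cyclic} if

\noindent
a) for each $U$ the functor $\ell_U:R\to\D(U)$, $N\mapsto(N\star P)|_U$, has a fully faithful right adjoint;

\noindent
b) for each $x\in X$ the functor $A\mapsto A*P$ on $\Sph_J$ factors through a t-exact functor $\Sph_J\to\D^b(\Rep(\cG))$.
\end{Def}

Let $\gamma:\D_J\to R$ denote the right adjoint of $N\mapsto N\star P$. It need not be continuous.

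\begin{Lm}\label{cyc}
Let $P$ be cyclic.

\noindent
1) We have $\gamma(K)\star P\iso K$ for $K\in\D^*_J$. The functor $\gamma$ is fully faithful on $\D^*_J$, and $\gamma(\D(U))$ is the right orthogonal of $\Ker\ell_U$.

\noindent
2) If $K\in\D^*_J$ and $\<N\star P,K\>=0$ for all $N\in R^c$, then $K=0$.

\noindent
3) $P$ is a retract of $\tau*P$.

\noindent
4) Let $Y\in\D^*_J$. Assume that for each $x\in X$ the identity of $Y$ factors as
$$
Y\to V*Y[-j]\stackrel{c}{\to}V*Y[j]\to Y
$$
with $j>0$ and $c\in\Ext^{2j}_{\Sph_J}(V,V)$. Then $Y=0$.
\end{Lm}

\begin{Prf}
1) The restriction of $\gamma$ to $\D(U)$ is the right adjoint of $\ell_U$. So the counit $\gamma(K)\star P\to K$ is an isomorphism over every sufficiently large $U$. The rest is formal.

2) The objects $\ell_U(N)$, $N\in R^c$, are compact generators of $\D(U)$. Hence so are their Verdier duals.

3) The Koszul resolution gives a map from the unit object to $\tau$ whose cone is an iterated extension of the objects $\wedge^i\cg[-i]$, $i\ge1$. Since $\Rep(\cG)$ is semisimple, the image of this map in $\D^b(\Rep(\cG))$ splits.

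4) By b), every element of $\Ext^{>0}(V,V)$ acts by zero on $V*P$. By adjunction, $c$ acts by zero on $\Ext^\bullet(P,V*Y')$ for any $Y'$.

Fix $E\in\Rep(\cG^I)$ and consider the functor $\cF\mapsto\Hom(P,(E\otimes\cF)\star Y)$ on $\D(X^I)$. It is continuous, because $P$ is small and all the objects $(E\otimes\cF)\star Y$ lie in a single $\D(U)$. If $\cF$ is a direct image from $(X-x)^I$, then $E\otimes\cF$ commutes with the action of $\Sph_J$ at $x$. In this case the identity of $(E\otimes\cF)\star Y$ factors through $c$, so our functor vanishes on $\cF$. The open sets $(X-x)^I$ cover $X^I$, so the functor is zero. Thus $\Hom(N\star P,Y)=\Hom(P,N^\vee\star Y)=0$ for all $N\in R^c$. So $\gamma(Y)=0$, and $Y=0$ by 1).
\end{Prf}

\begin{Pp}\label{cycH}
The object $P_H$ is cyclic.
\end{Pp}
\begin{Prf}
It is small because $\Poinc$ is compact. By (A) and (B), the functor $N\mapsto(N\star\Poinc)|_U$ has a fully faithful right adjoint, namely the composition $\D(U)\hookrightarrow\QCoh(\LS)\hookrightarrow R$. This functor preserves compact objects, and $\ell_U$ is obtained from it by conjugating with $N\mapsto N^\vee$ and $\DD$. The counit for $\ell_U$ is the transpose of the original counit, so it is an isomorphism. This proves a).

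The functor $A\mapsto A*\Poinc$ factors through the Whittaker category of the affine Grassmannian, which is the derived category of $\Rep(\cG)$ by \cite{FGV}. Applying $\DD$, we get b).
\end{Prf}

\No{4.2} We need the following description of very unstable bundles.

\begin{Lm}\label{split}
For each $d$ there is $U\subset\Bun_J$ such that every point outside $U$ has the form $L\oplus\cE'\oplus L^*$. Here $L\ne0$ is isotropic, $\cE'$ is a bundle of the same type and smaller rank, and $\mu_{\min}(L)\ge d+\max(0,\mu_{\max}(\cE'))$.
\end{Lm}
\begin{Prf}
We may assume $d>2g$. Let $\mu_1>\dots>\mu_s$ be the positive Harder--Narasimhan slopes and set $\mu_{s+1}=0$. The number $s$ is at most the rank of $J$. So if $\mu_1$ is large then $\mu_i-\mu_{i+1}\ge d$ for some $i$. Let $L$ be the $i$-th step of the filtration and $\cE'=L^\perp/L$. Since $\H^1(L\otimes\cE')=\H^1(L\otimes L)=0$, the parabolic reduction given by $L$ comes from the Levi subgroup.
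\end{Prf}

\begin{Pp}\label{cycG}
The object $P_G$ is cyclic.
\end{Pp}
\begin{Prf}
\Step1 The object $P_G|_U$ corepresents the coherent cohomology of $U$, so it is compact \cite{DG1}. Let us show that $P_G\in\D^*_G$.

Take $M=L\oplus M'\oplus L^*$ as in Lemma~\ref{split} with $d$ large, and set $r=\on{rk}L$, $e=\deg L$. Let $\Gm$ act on the three summands with weights $1,0,-1$. It acts on $\cA_M$ with weight $2e$. The fibre of $P_G$ at $M$ is an $\cA^{n+3/2}$-twisted D-module on $B\Gm$. So $\Gm$ acts on its cohomology with the single weight $(2n+3)e$.

On the other hand, this fibre has an exhaustive filtration with associated graded $\Sym(\RG(X,\on{ad}M)[1])$. The part of $\on{ad}M$ of positive weight is $(L\otimes M')\oplus\Sym^2L$. It has no $\H^1$, so it contributes only an exterior algebra. Hence every weight of the associated graded is at most
$$
\chi(L\otimes M')+2\chi(\Sym^2L)=(2n+2)e+(1-g)r(2n-r+1).
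$$
For $d$ large this is less than $(2n+3)e$, and the fibre vanishes.

\Step2 We have $P_G=\Loc(\VV_0)$, where $\VV_0$ is the vacuum module of level $-n-\frac32$. By Proposition~\ref{KL} of the Appendix, $E\mapsto E*\VV_0$ is a t-exact equivalence between the derived category of $\Rep(\cG)$ and $\KL$. This gives b).

The same formula defines a functor between the corresponding factorization categories over each $X^I$. It sends universally locally acyclic (ULA) generators to ULA objects, and it is an equivalence over each diagonal stratum. So it is an equivalence (\cite{Ras}, Appendix~B). Thus $\KL_{\on{Ran}}$ is the nonunital version of $R$. The natural functor from it to $R$ has a fully faithful right adjoint (\cite{GLC2}, Appendix~H), and $\Loc$ is the composition of this functor with $N\mapsto N\star P_G$. Now a) follows from (C).
\end{Prf}

Propositions~\ref{cycH} and \ref{cycG} hold in every rank, and we use them in every rank.

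\Sect{5. The Weil category}

\No{5.1} Here $n$ and $m$ are arbitrary. We recall the D-module form of the geometric Weil representation (\cite{LL}; \cite{BDFRT}, Sect.~2; \cite{BFKT}, 2.1).

Fix $x\in X$ with a local parameter $t$. The sections of $M_0\otimes W_0\otimes\Omega^{1/2}$ over the punctured disc at $x$ form a symplectic Tate space. The regular sections form a lagrangian lattice $\Lambda$. The loop group of $G_n\times H_m$ acts on the category of discrete modules over the Weyl algebra of this space, with a twist by the square root of the determinant. Let $\cW$ be the category of $(G_n\times H_m)(\cO_x)$-equivariant objects. It carries commuting actions $*_G$ and $*_H$ of $\Sph_{G_n}$ and $\Sph_{H_m}$. For a lagrangian lattice $\Lambda'$ let $\delta_{\Lambda'}$ be the module freely generated by a vector killed by $\Lambda'$. Set $\delta=\delta_\Lambda\in\cW$.

For $(M,W)\in\Bun_{G_n}\times\Bun_{H_m}$ set $\MM=M\otimes W\otimes\Omega^{1/2}$. The space $\Gamma=\H^0(X-x,\MM)$ is a discrete lagrangian subspace, so it acts on Weyl modules as an abelian Lie algebra. For $\cT\in\cW$ the derived coinvariants
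\begin{equation}\label{fibre}
\Theta(\cT)_{(M,W)}=\H_\bullet(\Gamma,\cT)
\end{equation}
are the fibres of a D-module $\Theta(\cT)$ twisted by $\det\RG(X,\MM)^{1/2}$. The connection comes from the quadratic elements of the Weyl algebra. This is the usual localization functor for the Weyl chiral algebra. Up to a constant line we have
$$
\det\RG(X,\MM)\iso\cA^{2m+1}\otimes\det\RG(X,W\otimes\Omega^{1/2})^{2n}
$$
(\cite{L1}, Sect.~7). So we view $\Theta(\cT)$ as a genuine D-module on $\Bunt_{G_n}\times\Bun_{H_m}$.

The construction is equivariant for the loop groups, so $\Theta$ commutes with both Hecke actions. It applies equally to finitely many moving points, compatibly with diagonals, and inserting $\delta$ at further points does not change the result. In particular, $\theta_{n,m}:=\Theta(\delta)$ does not depend on $x$.

\No{5.2} Coinvariants of $\delta$ define in the same way a twisted D-module $\theta(\MM)$ for any family $\MM$ of bundles with an $\Omega$-valued symplectic form. This is the theta-sheaf of \cite{L1}. Its fibres are one-dimensional, and
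\begin{equation}\label{mult}
\theta(\MM_1\oplus\MM_2)\iso\theta(\MM_1)\otimes\theta(\MM_2).
\end{equation}

Suppose $\MM$ is an extension of a bundle $\LL'$ by a lagrangian subbundle. Let $p:\cX\to S$ be the space of global sections of $\LL'$ over the base $S$. The extension class defines a fibrewise quadratic function $q$ on $\cX$. Realize the Weyl algebra as differential operators on the sections of $\LL'$ over the punctured disc. Then $\delta$ is the delta-function of the regular sections, and $\Gamma$ is the conormal space to $\H^0(X-x,\LL')$ shifted by $dq$. So, up to a shift,
\begin{equation}\label{gauss}
\theta(\MM)\iso p_*q^!\exp,
\end{equation}
which is the formula of (\cite{L1}, 2.2 and 5.2). Here the twist is trivialized by $\det\RG(X,\LL')$. This agrees with the convention of 5.1. Indeed, if $L$ is fixed and $\cE$ varies with fixed determinant, then $\det\RG(X,L\otimes\cE)$ and $\det\RG(X,\cE)^{\on{rk}L}$ differ by a constant line.

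Locally in the smooth topology $M$ has a lagrangian subbundle. So (\ref{gauss}) shows that $\theta_{n,m}$ is bounded and holonomic over each quasi-compact open substack.

\No{5.3} We need two local calculations. For lagrangian lattices $\Lambda,\Lambda'$ set $d=\dim\Lambda/(\Lambda\cap\Lambda')$. Then $\Hom(\delta_\Lambda,\delta_{\Lambda'})$ is a line placed in degree $d$.

\begin{Lm}\label{lagr}
If $\Gamma\cap\Lambda\to\Lambda/(\Lambda\cap\Lambda')$ is surjective, then a nonzero map $\delta_\Lambda\to\delta_{\Lambda'}[d]$ induces an isomorphism on $\H_\bullet(\Gamma,\cdot)$.
\end{Lm}
\begin{Prf}
Pick complements $B\subset\Gamma\cap\Lambda$ and $B'\subset\Lambda'$ to $\Lambda\cap\Lambda'$ in $\Lambda$ and $\Lambda'$. The subspace $B\oplus B'$ is symplectic. All three lagrangians are compatible with the decomposition into $B\oplus B'$ and its orthogonal complement, and $\Lambda,\Lambda'$ have the same component in the complement. So we may assume that the whole space is $B\oplus B'$ and $\Gamma=\Lambda=B$. Then $\H_\bullet(\Gamma,\cdot)\iso\Hom(\delta_B,\cdot)[d]$. The induced map between lines sends the identity to the given nonzero morphism.
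\end{Prf}

\begin{Lm}\label{lefschetz}
Assume $n\ne m$, and let $J$ be the one of the groups $G_n,H_m$ of larger rank. Set $j=2|n-m|-1$, and let $V\in\Sph_J$ be the standard object. There is $c\in\Ext^{2j}(V,V)$ such that the identity of $\delta$ factors as
$$
\delta\to V*_J\delta[-j]\stackrel{c}{\to}V*_J\delta[j]\to\delta .
$$
\end{Lm}
\begin{Prf}
View D-modules on $t^{-1}\Lambda/\Lambda=M_0\otimes W_0$ as Weyl modules, so that $\delta$ is the delta-function at $0$. If $J=H_m$, let $Y\subset\PP(W_0)$ be the quadric and set $C_0=M_0$. If $J=G_n$, let $Y=\PP(M_0)$ and let $C_0\subset W_0$ be the isotropic cone. In both cases $\dim Y-\dim C_0=j$. Besides, $C_0$ is a rational homology manifold, because an odd-dimensional quadric has the rational cohomology ring of a projective space.

Let $C\to Y$ be the bundle of cones with fibre $\lambda\otimes C_0$ over $\lambda$, and let $\pi:C\to M_0\otimes W_0$ be the natural proper map. Then
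$$
V*_J\delta\iso\pi_*\CC_C[\dim C].
$$
This is the calculation in the proof of (\cite{BFKT}, Lemma~3.1.1), which does not use $n=m$. Namely, for $H_m$ the translate of $\delta$ by $\lambda\in Y$ is the delta-function of $M_0\otimes\lambda$. For $G_n$ the translates over $\lambda$ are the exponentials of the multiples of the quadratic form on $\lambda\otimes W_0$. Integrating over these multiples gives the delta-function of the isotropic cone.

Let $i:Y\to C$ be the zero section. The maps $i_*i^!\CC_C\to\CC_C\to i_*i^*\CC_C$, together with the unit and the trace of $\H^\bullet(Y)$, give the first and the third arrows. Let $h\in\H^2(\Gr^\alpha_J)$ be the equivariant hyperplane class pulled back from $Y$, and take $c=h^j$. The composition is the scalar $\int_Yh^j\epsilon$, where $\epsilon\in\H^{2\dim C_0}(Y)$ is the class of $i^!\CC_C\to i^*\CC_C$. The class $\epsilon$ is induced from the analogous $\Gm$-equivariant class for the vertex of $C_0$, which is nonzero by the localization theorem. So $\epsilon$ is a nonzero multiple of $h^{\dim C_0}$, and the scalar is nonzero.
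\end{Prf}

\Sect{6. Nonvanishing of theta-lifts}

\medskip
\begin{Prf}{\it of Theorem~\ref{nonvan}}\ \
Let $J$ be $G_n$ or $H_n$, and let $K\in\D(U)$ with $U\subset\Bun_J$. Write $J'_m$ for the group of the other type and of rank $m\ge0$, and $K_m\in\D_{J'_m}$ for the theta-lift of $K$. Assume $K_n=0$.

\Step1 Let $L$ be a bundle of rank $r$ with $\H^0(X,\cE\otimes L^*\otimes\Omega^{1/2})=0$ for all $\cE\in U$. This holds as soon as $\mu_{\min}(L)$ is large. By (\ref{gauss}), the sheaf $\theta(\cE\otimes(L\oplus L^*)\otimes\Omega^{1/2})$ is a shifted constant sheaf on $U$. So (\ref{mult}) gives, up to a shift, an isomorphism of fibres
\begin{equation}\label{tower}
(K_m)_{L\oplus\cE'\oplus L^*}\iso(K_{m-r})_{\cE'}
\end{equation}
for every $J'_{m-r}$-bundle $\cE'$. Taking $m=n$, we see that $K_i=0$ for all $i\le n$.

\Step2 Let $m>n$ and assume $K_i=0$ for $i<m$. By (\ref{tower}) and Lemma~\ref{split}, the fibres of $K_m$ vanish outside a quasi-compact open substack. So $K_m\in\D^*_{J'_m}$. Apply $\Theta$ to the factorization of Lemma~\ref{lefschetz} and pair with $K$. This shows that $K_m$ satisfies the assumption of Lemma~\ref{cyc}, 4), so $K_m=0$. By induction, $K_m=0$ for all $m$.

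\Step3 Let $\cE_1$ be a point of $U$, and extend scalars to its field of definition. Set $L=\cE_1\otimes\Omega^{1/2}$ and $m=\on{rk}L$. Let $A=\H^1(X,\wedge^2L)$ if $J=G_n$, and $A=\H^1(X,\Sym^2L)$ if $J=H_n$. The dual space $A^*$ consists of the alternating (resp., symmetric) forms on $\cE_1$. A point of $A$ defines an orthogonal (resp., symplectic) extension of $L^*$ by $L$. Adding $\cO$ in the first case, we get a map $A\to\Bun_{J'_m}$.

Set $K'=K\otimes\theta_{n,0}$ in the first case and $K'=K$ in the second. Let $\cX$ be the stack of pairs $(\cE\in U,\ s:\cE_1\to\cE)$. Let $\mu:\cX\to A^*$ send such a pair to the pull-back of the form of $\cE$ under $s$. By (\ref{mult}) and (\ref{gauss}), the inverse image of $K_m$ on $A$ is, up to a shift, the Fourier transform of $\mu_*(K'|_{\cX})$. Hence $\mu_*(K'|_{\cX})=0$.

The fibre of $\mu$ over the given form on $\cE_1$ classifies isometries $s:\cE_1\iso\cE$. It consists of one point for $G_n$ and of two points for $H_n$, and these points map to $\cE_1\in U$. By base change, $K'_{\cE_1}=0$. The fibres of $\theta_{n,0}$ are nonzero, so $K_{\cE_1}=0$. Thus $K=0$.
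\end{Prf}

\Sect{7. A kernel of bounded support}

\No{7.1} From now on $m=n$. Set $\gG=\Sym(\cg[-2])\otimes\Sym(V[-1])$. Since $V$ is odd, both factors are polynomial algebras. We use the following result.

\smallskip\noindent
(D) (\cite{BFKT}, Theorem~2.2.1 and Sect.~3.1--3.2). The locally compact objects of $\cW$ form a category equivalent to that of perfect $\cG$-equivariant $\gG$-modules, with $\delta$ corresponding to $\gG$. The equivalence commutes with the action of $\Sph_G\otimes\Sph_H$. On modules each factor acts by tensor product along a moment map $\Sym(\cg[-2])\to\gG$, which becomes an isomorphism modulo $V$. As $E$ runs through the irreducible representations of $\cG$, the objects $E*_G\delta\iso E*_H\delta$ are irreducible objects of the heart, pairwise non-isomorphic.

\begin{Def}
Let $\cT\in\cW$ correspond to the module $\gG/V\gG$. Set $\cK=\Theta(\cT)$.
\end{Def}

By the Koszul resolution, $\cT$ is an iterated extension of the objects $\wedge^iV*\delta$, $0\le i\le2n$, with no shifts. So $E*_G\cT$ and $E*_H\cT$ lie in the heart for all $E\in\Rep(\cG)$. Besides, $\cK$ is bounded and holonomic over each quasi-compact open substack. Both $\tau_G*\cT$ and $\tau_H*\cT$ correspond to the augmentation module of $\gG$, so
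\begin{equation}\label{tau}
\tau_G*\cT\iso\tau_H*\cT .
\end{equation}

\begin{Pp}\label{support}
The kernel $\cK$ has bounded support.
\end{Pp}
\begin{Prf}
Let $J$ be one of $G,H$, let $J'$ be the other, and fix $U\subset\Bun_{J'}$. By Lemma~\ref{split}, a $J$-bundle $\cE$ outside a large quasi-compact open substack has an isotropic line subbundle $L$ of large degree. We show that $\cK$ then vanishes on $\{\cE\}\times U$.

Multiplication by $V\subset\gG$ defines a natural transformation
$$
a_Y:Y\to V*_JY[1]
$$
on the locally compact objects $Y\in\cW$. By (D), it commutes with the action of $\Rep(\cG)$ through $J'$. By construction, $a_{\cT}=0$.

In the variety of modifications of $\cE$ of type $\Gr^\alpha_J$ at $x$, consider the open subset $O$ where $\lambda$ is not orthogonal to $L_x$. It is an affine space. Composing $\Theta(a_Y)$ with the restriction to $O$, we get a morphism of D-modules on $\Bun_{J'}$, natural in $Y$,
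$$
\eta_Y:\ \Theta(Y)|_{\{\cE\}\times\Bun_{J'}}\to\on{pr}_*\bigl(\Theta(Y)|_{O\times\Bun_{J'}}\bigr).
$$
Here $\on{pr}$ is the projection to $\Bun_{J'}$, and we omit a shift independent of $Y$.

Consider $Y=\delta$. For the lattices $\Lambda'$ given by the points of $\Gr^\alpha_J$, the number $d=\dim\Lambda/(\Lambda\cap\Lambda')$ equals $\dim\Gr^\alpha_J+1$. Indeed, $d=2n+1$ for $J=G$ and $d=2n$ for $J=H$. So $\Ext^1(\delta,V*_J\delta)=\H^0(\Gr^\alpha_J)$. The nonzero element $a_\delta$ therefore restricts at every point of $\Gr^\alpha_J$ to a nonzero map $\delta_\Lambda\to\delta_{\Lambda'}[d]$.

Let $\cE'$ be a $J'$-bundle such that $L\otimes\cE'\otimes\Omega^{1/2}$ is generated at $x$ by its global sections. At each point of $O$ the map $L_x\to\cE_x/\lambda^\perp$ is an isomorphism. So by (\ref{modif}) the assumption of Lemma~\ref{lagr} holds at each point of $O$. Since $O$ is contractible, $\eta_\delta$ is an isomorphism at $\cE'$.

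For $Y=\wedge^iV*_{J'}\delta$ the map $\eta_Y$ is obtained by applying a Hecke functor to $\eta_\delta$. These finitely many functors have finite radius. So, once $\deg L$ exceeds a bound depending only on $U$, all these maps are isomorphisms over $U$. The same then holds for $\eta_{\cT}$. Since $\eta_{\cT}=0$, our assertion follows.
\end{Prf}

\No{7.2} We now compare the two Hecke actions on $\cK$ for moving points, which are allowed to meet each other and $x$.

\begin{Pp}\label{hecke}
The functors $N\mapsto N\star_G\cK$ and $N\mapsto N\star_H\cK$ on $R$ are isomorphic.
\end{Pp}
\begin{Prf}
\Step1 Let $\cW_I$ be the category over $X^I$ of Weyl modules at the points $y_i$, $i\in I$, and $x$. Let $\cT_I\in\cW_I$ be obtained from $\cT$ by inserting $\delta$. Consider the objects $E*_G\cT_I$ and $E*_H\cT_I$ for $E\in\Rep(\cG^I)$. They are ULA over $X^I$, since the vacuum and the Satake sheaves are. By 7.1, all their fibres lie in the heart.

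For two such objects, the inner Hom with values in $\D(X^I)$ commutes with taking fibres. So its fibres are placed in degrees $\ge0$. Its de Rham cohomology is therefore placed in degrees $\ge0$, and its cohomology with supports in a proper closed subset is placed in degrees $\ge2$. We conclude that there are no negative $\Ext$'s between these objects, and that a morphism given over a dense open subset of $X^I$ extends uniquely. Such morphisms respect the equivariant structures, the groups being connected. The same holds without the point $x$, for the objects $E*_G\delta_I$ and $E*_H\delta_I$.

\Step2 For $E\in\Rep(\cG)$ irreducible, the morphisms $E*_G\delta\to E*_H\delta$ at a moving point form a rank one local system on $X$ by (D). It descends from a line equivariant under the automorphism group of the formal disc with its theta-characteristic. This group is connected, so the local system is trivial. Choose an isomorphism $\phi_E$ over $X$ for each irreducible $E$, taking the identity for the trivial one, and extend additively.

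By factorization and Step~1, exterior products of these isomorphisms extend to isomorphisms $\phi_E:E*_G\delta_I\iso E*_H\delta_I$ for all $E\in\Rep(\cG^I)$. The restriction of $\phi_{E_1\boxtimes E_2}$ to the diagonal differs from $\phi_{E_1\otimes E_2}$ by a natural automorphism of $E_1\otimes E_2$. These automorphisms define a symmetric monoidal structure on the identity functor of $\Rep(\cG)$. Associativity and symmetry follow from the uniqueness of extensions over $X^3$ and $X^2$. The resulting tensor autoequivalence is isomorphic to the trivial one. So, after rescaling the $\phi_E$, our isomorphisms are compatible with all diagonals.

\Step3 Over $(X-x)^I$ we get isomorphisms $\phi_E\boxtimes\on{id}_{\cT}:E*_G\cT_I\iso E*_H\cT_I$. By Step~1 they extend to $X^I$ and are natural in $E$ and $I$. There are no higher coherences to check, because the mapping spaces are discrete. Applying $\Theta$, we obtain an isomorphism between the two systems of functors that define our functors on $R$.
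\end{Prf}

\begin{Prf}{\it of Theorem~\ref{kernel}}\ \
The kernel has bounded support by Proposition~\ref{support}. For $N\in R^c$ part 1) follows from Proposition~\ref{hecke} and (\ref{transp}), functorially in $N$. Both sides are continuous in $N$, so it holds for all $N$. Part 2) follows from (\ref{tau}) and (\ref{transp}).

3) Let $\gm=V\gG$, and let $Y^\vee$ denote the dual of a perfect $\gG$-module $Y$. For $k\ge1$ we have compatible triangles
$$
(\gG/\gm^k)^\vee\to\gG\to(\gm^k)^\vee .
$$
The module $\gG/\gm$ is self-dual, so the first term is an iterated extension of objects $E*\cT$. The $k$-th power of the maximal ideal of a polynomial ring has a linear free resolution. Since $V$ is placed in degree one, $(\gm^k)^\vee$ is an iterated extension of objects $E*\delta[k]$. By (\ref{fibre}), the fibres of $\Theta((\gm^k)^\vee)$ are placed in degrees $\le-k$. So $\on{colim}_k\Theta((\gm^k)^\vee)=0$, and
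$$
\theta_{n,n}\iso\on{colim}_k\Theta((\gG/\gm^k)^\vee).
$$

Let $K\in\D^*_G$ with $FK=0$. The pairing of $K$ with $\Theta(E*_H\cT)$ is $E*FK=0$. So the theta-lift of $K$ vanishes, and $K=0$ by Theorem~\ref{nonvan}. The arguments for $F'$ are the same.
\end{Prf}

\Sect{8. The equivalence}

\No{8.1} We first show that $FP_G$ has finiteness properties, although $P_G$ is not holonomic. Call $K\in\D^*_J$ {\it strongly tempered} if it is a retract of $\tau*K$. By Lemma~\ref{cyc}, $P_G$ and $P_H$ are strongly tempered. By Theorem~\ref{kernel}, the functors $F$ and $F'$ preserve this property.

\begin{Lm}\label{safe}
Let $K$ be strongly tempered, and bounded and holonomic over each $U$. Then $K$ is small, and its image under $F$ (resp., $F'$) satisfies the same assumptions.
\end{Lm}
\begin{Prf}
Let $q:U^x\to U$ be the $J$-torsor of trivializations of the fibre at $x$. The stack $U^x$ has unipotent stabilizers. So its coherent D-modules are compact, and direct images along $U^x$ preserve bounded holonomic complexes (\cite{DG1}, Sect.~10).

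Up to a shift, the functor $q_*q^!$ is the tensor product with the Koszul complex of the generators of $\H^\bullet(BJ)$. These generators act on $\tau*K$ through $\Ext^{>0}(\tau,\tau)=0$, so they act by zero on $K$. Hence $K|_U$ is a retract of a shift of $q_*q^!K$. The Koszul complex is self-dual, so $\Hom(q_*q^!K,Y)$ is a shift of $\Hom(q^!K,q^!Y)$. The latter is continuous in $Y$, and therefore $K$ is small.

Likewise, over any $U'$ the image of $K$ is a retract of the direct image of a bounded holonomic complex under $U^x\times U'\to U'$, for $U$ large. This gives the second assertion.
\end{Prf}

\begin{Pp}\label{small}
The object $FP_G$ is small.
\end{Pp}
\begin{Prf}
Set $K_1=F'P_H$. By Lemma~\ref{safe}, both $K_1$ and $FK_1$ are small.

Let $U\subset\Bun_G$. Suppose that $K\in\D(U)$ pairs to zero with $N\star K_1$ for all $N\in R^c$. Then $\<N\star P_H,FK\>=0$ for all such $N$. So $FK=0$ by Lemma~\ref{cyc}, and $K=0$ by Theorem~\ref{kernel}. This means that the Verdier duals of the compact objects $(N\star K_1)|_U$ generate $\D(U)$. Hence these objects themselves generate $\D(U)$, and $P_G|_U$ lies in the thick subcategory they span.

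Given $U'\subset\Bun_H$, choose $U$ such that the functor $Y\mapsto(FY)|_{U'}$ factors through the restriction to $U$. Then $(FP_G)|_{U'}$ lies in the thick subcategory spanned by the compact objects $(N\star FK_1)|_{U'}$.
\end{Prf}

\begin{Pp}\label{span}
The object $P_H$ lies in the thick subcategory of $\D_H$ spanned by the objects $N\star FP_G$, $N\in R^c$.
\end{Pp}
\begin{Prf}
\Step1 Set $C=\DD(FP_G)$. It is compact by Proposition~\ref{small}. It is a retract of a shift of $\tau*C$, so it is tempered. By (A), it corresponds to a perfect complex $S$ on $\LS$.

\Step2 Let us show that the support of $S$ is all of $\LS$. Semisimple local systems are closed points of $\LS$, and they are dense. Indeed, for $g\ge2$ the irreducible ones are already dense (\cite{BD}, 2.11). For $g=1$ density follows from Richardson's theorem on commuting pairs \cite{Ri} and the Riemann--Hilbert correspondence. For $g=0$ there is only one point.

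Suppose that a closed point $\sigma$ is not in the support of $S$. Choose a nonzero perfect complex $Z$ supported at $\sigma$ (\cite{AG}, 9.2 and 10.6), and set $K=Z\star P_H$. Perfect complexes lie in the thick subcategory spanned by the image of $R^c$, so $K\in\D^*_H$.

We claim that $K\ne0$. Otherwise $Z$ kills $\D^*_H$ by Lemma~\ref{cyc}, 1). Being dualizable, $Z$ commutes with limits. Every $Y\in\D_H$ is the limit of the objects $Y|_U\in\D(U)$, so $Z$ kills $\D_H$. This contradicts (A).

On the other hand, $Z^\vee\star C=0$. So for $N\in R^c$ we have
$$
\<N\star P_G,F'K\>\iso\<FP_G,N\star K\>\iso\Hom(C,N\star Z\star P_H)\iso\Hom(Z^\vee\star C,N\star P_H)=0 .
$$
Then $F'K=0$ by Lemma~\ref{cyc}, 2), contrary to Theorem~\ref{kernel}.

\Step3 By Step~2, tensoring with $S^\vee$ is conservative on $\QCoh(\LS)$. So the compact objects $N\otimes S$, $N\in R^c$, generate this category, and $\cO$ lies in the thick subcategory they span. In other words, $\Poinc$ lies in the thick subcategory spanned by the objects $N\star C$. It remains to apply $\DD$.
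\end{Prf}

\No{8.2} Write $\gamma_G,\ell^G_U$ and $\gamma_H,\ell^H_U$ for the functors of 4.1 attached to $P_G$ and $P_H$.

\begin{Pp}\label{cofinal}
The two families of full subcategories $\gamma_G(\D(U))$, $U\subset\Bun_G$, and $\gamma_H(\D(U'))$, $U'\subset\Bun_H$, of $R$ are cofinal with each other.
\end{Pp}
\begin{Prf}
By Proposition~\ref{span}, there are $N_1,\dots,N_r\in R^c$ such that $P_H$ lies in the thick subcategory spanned by the $N_i\star FP_G$. By Theorem~\ref{kernel}, 1), for every $N\in R$
\begin{equation}\label{key}
N\star P_H\ \mbox{ lies in the thick subcategory spanned by the }\ N_i\star F(N\star P_G).
\end{equation}

\Step1 Fix $U'\subset\Bun_H$. The functor $F$ and the objects $N_i$ have finite radius. So (\ref{key}) shows that $\Ker\ell^G_U\subset\Ker\ell^H_{U'}$ for $U$ large. Passing to right orthogonals, we get $\gamma_H(\D(U'))\subset\gamma_G(\D(U))$.

\Step2 Fix $U\subset\Bun_G$. Choose $U'$ such that $N_i\star F(\D(U))\subset\D(U')$ for all $i$. Let $K\in\D(U)$ and $N=\gamma_G(K)$, so that $N\star P_G\iso K$. By (\ref{key}), the object $K'=N\star P_H$ lies in $\D(U')$.

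Let $Q$ be the cone of the unit map $N\to\gamma_H(K')$. By Lemma~\ref{cyc}, 1), we have $Q\star P_H=0$. Hence $Q$ kills all of $\D^*_H$, and in particular it kills $FP_G$. By Step~1, both $N$ and $\gamma_H(K')$ lie in $\gamma_G(\D^*_G)$. So $Q=\gamma_G(K'')$ for some $K''\in\D^*_G$. Now
$$
FK''\iso F(Q\star P_G)\iso Q\star FP_G=0 .
$$
By Theorem~\ref{kernel}, 3), $K''=0$. So $Q=0$ and $N\in\gamma_H(\D(U'))$.
\end{Prf}

\begin{Prf}{\it of Theorem~\ref{main}}\ \
By Proposition~\ref{cofinal}, $\gamma_G(\D^*_G)$ and $\gamma_H(\D^*_H)$ are the same full subcategory $\cC\subset R$. It is stable under $R^c$, because the right adjoint $\gamma_J$ commutes with the action of dualizable objects. By Lemma~\ref{cyc}, the functors $N\mapsto N\star P_J$ are equivalences of $R^c$-module categories $\cC\iso\D^*_J$ for $J=G,H$.

We have $\D_J=\lim_U\D(U)$. So the assignment $Y\mapsto\Hom(Y,\cdot)$ identifies the opposite category of $\D_J$ with the category of those functors on $\D^*_J\iso\cC$ whose restriction to each $\gamma_J(\D(U))$ is corepresentable. Each of these subcategories is reflective in $R$, and a corepresentable functor stays corepresentable on a reflective subcategory. By Proposition~\ref{cofinal}, the conditions for $J=G$ and for $J=H$ are therefore the same. This gives an equivalence $\Phi:\D_G\iso\D_H$ extending $\D^*_G\iso\D^*_H$.

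Under both identifications $N\in R^c$ acts by precomposition with the functor $N^\vee\otimes\cdot$ on $\cC$. So $\Phi$ is $R^c$-linear, and it is $R$-linear by continuity. Both $P_G$ and $P_H$ correspond to the functor $\Hom_R(\mathbf 1,\cdot)$ on $\cC$, so $\Phi(P_G)\iso P_H$. The last assertion of the theorem follows from (A).
\end{Prf}

\Sect{Appendix A. Kac--Moody modules of shifted level $-\frac12$}

\No{A.1} Normalize the invariant form of $\mathfrak{sp}_{2n}$ so that the long roots $\pm2\epsilon_i$ have square length 2. The dual Coxeter number is $n+1$. Let $\KL$ be the Kazhdan--Lusztig category of level $-n-\frac32$, so the shifted level is $\kappa=-\frac12$. It is compactly generated by the Weyl modules $\VV_\lambda$, induced from the irreducible $G$-modules of highest weight $\lambda$.

The following statement is a form of the fundamental local equivalence (cf. \cite{Ga,CDR}). We give a direct proof at the level we need.

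\begin{Pp}\label{KL}
The functor $E\mapsto E*\VV_0$ is a t-exact equivalence from the derived category of $\Rep(\cG)$ to $\KL$.
\end{Pp}
\begin{Prf}
\Step1 Let us show that each $\VV_\lambda$ is irreducible. We use the Jantzen sum formula for generalized Verma modules (\cite{KK,GK}). Its terms are indexed by the real affine roots $\beta+k\partial$, $k\ge1$, whose coroot takes a positive integral value on the $\rho$-shifted highest weight. Here $\partial$ is the basic imaginary root. Each term is the alternating sum, over the finite Weyl group $W$, of the characters of the Verma modules attached to the reflected weight.

Set $p=\<\lambda+\rho,\beta^\vee\>$. The value of the coroot is $p-j$, where $j=k$ for $\beta$ short and $j=k/2$ for $\beta$ long. So the terms are indexed by $\beta>0$ and integers $0<j<p$. The reflected weight has finite part $\lambda+\rho-(p-j)\beta$, and its depth is proportional to $j(p-j)$. The reflection $s_\beta$ exchanges the terms $j$ and $p-j$. So the sum vanishes, and $\VV_\lambda$ is irreducible.

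Thus $\VV_\mu$ is isomorphic to its contragredient, which as a $G(\cO)$-module is coinduced from $G$. By Frobenius reciprocity, $\Hom_{\KL}(\VV_\lambda,\VV_\mu)$ is $\CC$ for $\lambda=\mu$ and zero otherwise. So $\KL$ is the derived category of a semisimple category with simple objects $\VV_\lambda$.

\Step2 We compute the class of $V*\VV_\lambda$ in the Grothendieck group of the affine category $\cO$. Write $\Delta(\mu)$ for the Verma module whose highest weight has finite part $\mu-\rho$. Then $[\VV_\lambda]=\sum_{u\in W}(-1)^{\ell(u)}[\Delta(u(\lambda+\rho))]$. Convolution with the standard D-module of an Iwahori orbit $w$ acts on the classes of Verma modules by the level $\kappa$ action of $w$ on $\mu$. This reduces to simple reflections, where it is the usual calculation for $\mathfrak{sl}_2$.

The object $V$ is a direct image from $\Gr^\alpha_G$, which has even dimension. The Iwahori orbits in $\Gr^\alpha_G$ pass through the points $t^\nu$, where $\nu$ is the coroot of a long root $\pm2\epsilon_i$. The translation $t^\nu$ has even length, and it shifts weights by $\kappa\cdot(\pm2\epsilon_i)=\mp\epsilon_i$. So the Cousin complex gives
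$$
[V*\VV_\lambda]=\sum_{u\in W}\ \sum_{\epsilon=\pm\epsilon_i}(-1)^{\ell(u)}[\Delta(u(\lambda+\rho+\epsilon))].
$$
By Brauer's formula, this is the class of the module induced from the tensor product of $M_0$ with the $G$-module of highest weight $\lambda$.

\Step3 The object $E*\VV_0$ is the complex of global sections of the twisted D-module $E$ on the affine Grassmannian. At negative level the functor of global sections is exact \cite{FG}, so $E*\VV_0$ lies in the heart. By Steps~1 and 2, $V^{\otimes j}*\VV_0$ is isomorphic to the module induced from $M_0^{\otimes j}$.

Our functor kills no nonzero $E$, because $E^\vee\otimes E$ contains the unit as a direct summand. So it is faithful. Since $(G,M_0)\iso(\cG,V)$, the injective map
$$
\Hom(V^{\otimes i},V^{\otimes j})\to\Hom(V^{\otimes i}*\VV_0,V^{\otimes j}*\VV_0)
$$
is a map between spaces of the same dimension, hence an isomorphism. On both sides every simple object is a direct summand of one of these objects. The assertion follows.
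\end{Prf}

\end{document}
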